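\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}

\title{Nematic order in the hard-rod model on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hard rods of length $k$ on $\Z^3$ at fugacity $z$, with no interaction other than excluded volume.
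We prove that the system has a nematic phase whenever $Ck^{-2}\log k\le z\le ck^{-1}$.
There are three Gibbs measures, one for each axis, in which nearly all rods point along that axis.
Each is translation invariant and has exponentially decaying correlations.
This is the three-dimensional counterpart of a theorem of Disertori--Giuliani (2013).
In three dimensions, the planar mechanism orders each lattice plane separately, and leaves infinitely many layered states with the same free energy to leading order.
We show that pairs of transverse rods remove this degeneracy, and we turn this exponentially weak effect into a Peierls estimate without using reflection positivity.
\end{abstract}

\section{Introduction}

A nematic liquid crystal has a preferred direction and no positional order.
Onsager~\cite{Ons} predicted that long rods form such a phase through excluded volume alone.
The standard lattice model for this prediction is the gas of straight $k$-mers~\cite{DiM,GD}.
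On $\Z^2$, nematic order was proved by Ioffe--Velenik--Zahradn\'ik~\cite{IVZ} for rods of variable length, and by Disertori--Giuliani~\cite{DG} for rods of fixed large length $k$ at fugacities $k^{-2}\ll z\ll k^{-1}$; see~\cite{HeRods} for an explicit bound on $k$.
Results in three dimensions are scarce, as He stresses in~\cite{HeV}.
Nematic order is known for hard plates with six orientations~\cite{DGJ}.
It is also known, in part of the conjectured regime, for a model of Heilmann--Lieb~\cite{HL} in which dimers are aligned by an attractive force~\cite{HeV}; see~\cite{JL,HeI} for earlier planar results of this kind.
For hard rods on $\Z^3$, simulations find a nematic phase when $k\ge7$~\cite{GKAO,VDR}, but we know of no proof for any $k$.

In this paper, we prove nematic order for long hard rods on $\Z^3$.

The obstacle is that two perpendicular rods can meet only if they lie in a common plane.
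Fill every horizontal plane with rods parallel to $e_1$ or to $e_2$, choosing the direction plane by plane.
As long as misaligned rods are ignored, all of these \emph{layered} states have exactly the same free energy.
An interface between two layers is free, so the Peierls condition behind~\cite{DG} fails.
Layered states are indeed seen in the simulations of Vigneshwar--Dhar--Rajesh~\cite{VDR}, who argued perturbatively that they are a finite-size effect.

A single vertical rod does not distinguish between layered states: its weight is about $ze^{-zk^2}$ in all of them.
Two adjacent vertical rods do, since they block the same line in one kind of layer and two different lines in the other.
This gives a change of direction between layers a cost of roughly $e^{-zk^2}$ per unit area, an instance of order by disorder in the sense of Bricmont--Slawny~\cite{BS}.
Degeneracies in other lattice liquid crystals were resolved by Hadas--Peled~\cite{HP} and He~\cite{HeIII} with the chessboard estimate, which is not available for long rods.

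Our proof has three steps.
First, we label small plane squares by the direction of the rods in them, as in~\cite{DG}.
A labelling of three-dimensional space has far too much entropy for a direct Peierls argument.
We therefore forget some of the labels, in such a way that those which remain propagate deterministically except at places that cost $czk^2$ each.
Second, we identify the heaviest sets of misaligned rods and compare each with its mirror image, which yields the cost of an interface.
Third, we sum out the small defects and obtain a contour model on a length scale exponential in $zk^2$.
It satisfies the Peierls condition, and we treat it by Pirogov--Sinai theory~\cite{Zah,BKL}.

Our range of fugacities is smaller than that of~\cite{DG} by a logarithmic factor at its lower end.
We construct three Gibbs measures, but we do not prove that there are no further periodic ones.

\paragraph{Model and main results}

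Let $I:=\{-\lfloor k/2\rfloor,\dots,\lceil k/2\rceil-1\}$.
The \textbf{$i$-rod} centered at $v\in\Z^3$ is the set $v+Ie_i$.
A \textbf{configuration} $\sigma$ is a set of pairwise disjoint rods.
A \textbf{Gibbs measure} at fugacity $z$ is a probability measure on configurations with the following property: given the rods centered outside a finite set, each compatible choice of $n$ rods centered inside it has probability proportional to $z^n$.
Let $\pi_m$ be the measure in which there are only $m$-rods, and the lines parallel to $e_m$ carry independent copies of the stationary one-dimensional gas at fugacity $z$.

\begin{theorem}[Nematic order]\label{thm:main}
There are constants $C_*,c_*>0$ such that, for $k\ge2$ and
\[
C_*\,k^{-2}\log k\le z\le c_*\,k^{-1},
\]
the model has Gibbs measures $\P_1,\P_2,\P_3$ with the following properties.
\begin{enumerate}
\item\label{it:inv} $\P_m$ is invariant under all translations of $\Z^3$.
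\item\label{it:loc} If an event $E$ depends only on the rods centered in a cube of side $k^2$, then $|\P_m(E)-\pi_m(E)|\le e^{-zk^2/2}$. In particular, for every rod $\rho$,
\[
\P_m(\rho\in\sigma)=z\,(1+O(zk))\ \text{ if $\rho$ is an $m$-rod},\qquad \P_m(\rho\in\sigma)\le e^{-zk^2/2}\ \text{ otherwise}.
\]
\item\label{it:dec} There is $\mu=\mu(k,z)>0$ such that, if $F_1,F_2$ take values in $[-1,1]$ and depend only on the rods centered in two cubes of side $n$ at distance $d$, then $|\Cov_{\P_m}(F_1,F_2)|\le C(n,k,z)\,e^{-\mu d}$.
\end{enumerate}
Permuting the coordinate axes permutes the three measures accordingly.
\end{theorem}

The range of $z$ is nonempty for all large $k$.
It corresponds to volume fractions from order $(\log k)/k$ up to a positive constant.

\paragraph{Organization of the paper}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:1d} treats the one-dimensional gas.
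Section~\ref{sec:layered} shows that departures from a layered structure are costly.
Section~\ref{sec:align} computes the cost of an interface between layers.
Section~\ref{sec:contours} derives the contour model and the Peierls estimate.
Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

\paragraph{Constants}
We write $A:=zk^2$, and $(i,j,l)$ always denotes a permutation of $(1,2,3)$.
The letters $C,c$ denote positive constants independent of $k$ and $z$.
The auxiliary constants $\delta,\kappa,K,\vartheta$ are fixed in this order, and $C_*,c_*$ last.
We use without comment that $k$ is large, that $zk=A/k$ is small, and that any fixed power of $k$ is at most $e^{A/1000}$.

\paragraph{Length scales}
Let
\[
\ell:=\lfloor k/4\rfloor,\qquad r:=k^2\ell,\qquad D:=\lceil e^A\rceil .
\]
The translates of $[0,n)^3$ by $n\Z^3$ are called \textbf{blocks} for $n=\ell$, \textbf{cells} for $n=r$, and \textbf{superblocks} for $n=Dr$.
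Two cubes of the same partition are \textbf{adjacent} if they coincide or touch, possibly only at a corner.
Connectedness refers to this relation.
Distances are in the sup norm, and distances between cells are counted in cells.
For a union $V$ of cells, $|V|$ is its number of cells and $\vol(V)$ its number of sites.
Lines and planes are always parallel to the axes, and an $i$-line is parallel to $e_i$.

\paragraph{Territories}
A \textbf{territory} is a function $s$ from a set of sites to $\{1,2,3\}$.
An $i$-line \textbf{conforms} to $s$ if $s=i$ on it, and an $i$-rod conforms if $s=i$ at its center.
A territory on a box is \textbf{layered} if, for some $l$, it omits the value $l$ and is constant on each plane perpendicular to $e_l$.
These planes are its \textbf{layers}.

\begin{lemma}\label{lem:layered}
Let $s,s'$ be territories on a box.
\begin{enumerate}[label=(\roman*)]
\item If every site lies on a line that conforms to $s$ across the box, then $s$ is layered.
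\item If $s\ne s'$ are layered, there is a plane parallel to some $e_i$ on which $s'=i$ and $s\neq i$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that the lines $(\cdot,a_2,a_3)$, $(b_1,\cdot,b_3)$ and $(c_1,c_2,\cdot)$ conform.
Each line through $(c_1,a_2,b_3)$ meets one of them at a right angle, so it cannot conform.
Hence some value $l$ is omitted, and a plane perpendicular to $e_l$ cannot contain conforming lines of both other directions.

(ii) Let $s$ omit $l$ and have layers perpendicular to $e_l$.
If $s'$ takes the value $l$, use a layer of $s'$ with this value.
Otherwise $s'$ is also constant on the planes perpendicular to $e_l$, and we use one on which $s\ne s'$.
\end{proof}

\subsection{The cluster expansion}

We use the theorem of Koteck\'y--Preiss~\cite{KP} in the following form; see also~\cite[Chapter~5]{FV}.
Consider finitely many polymers, each with a complex weight $w$ and a connected support $\gamma$ made of cells (or of superblocks).
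Let $\Xi$ be the sum of $\prod w$ over families with pairwise non-adjacent supports.
Suppose that, for some $\kappa\ge0$ and every cell $x$,
\begin{equation}\label{eq:KP}
\sum_{\gamma\ni x}|w(\gamma)|\,e^{(\kappa+1)|\gamma|}\le\frac1{27}.
\end{equation}
Then $\Xi\ne0$ and $\log\Xi=\sum_X\Phi(X)$, where $X$ ranges over connected sets.
Here $\Phi(X)$ collects the terms of the Taylor series in the weights whose supports have union $X$.
Moreover,
\begin{equation}\label{eq:KP2}
\sum_{X\ni x}|\Phi(X)|\,e^{\kappa|X|}\le1,
\end{equation}
and this remains true if all terms of the series are replaced by their absolute values.

\section{The one-dimensional system}\label{sec:1d}

Let $p>0$ solve $e^{-p}+ze^{-pk}=1$, so that $z(1-zk)\le p\le z$.
The partition function of rods inside an interval of $n$ sites is $e^{pn}u_n$.
Here $u_n$ is the probability that $n$ is hit by a renewal process with steps $1$ and $k$, of probabilities $e^{-p}$ and $ze^{-pk}$.
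A point is missed exactly when a long step jumps over it, so
\begin{equation}\label{eq:renewal}
u_n=1-ze^{-pk}\sum_{a=1}^{k-1}u_{n-a}\qquad(n\ge0),
\end{equation}
where $u_n=0$ for $n<0$.
Put $u_\infty:=(1+(k-1)ze^{-pk})^{-1}$, so that $e^{-zk}\le u_\infty\le e^{-0.9zk}$.
From~\eqref{eq:renewal} we get $1-zk\le u_n\le 1$, and then
\begin{equation}\label{eq:un}
|u_n-u_\infty|\le(zk)^{\lfloor n/k\rfloor},\qquad u_n\,e^{p(k-1)}\le e^{C(zk)^2}\quad(k-1\le n\le\infty).
\end{equation}

The \textbf{state} $\xi\in\{0,\dots,k-1\}$ of a line at a given place is the number of following sites at which earlier rods forbid a center.
The transfer matrix $T$ has nonzero entries $T(0,0)=1$, $T(0,k-1)=z$, and $T(\xi,\xi-1)=1$ for $\xi\ge1$.
Its eigenvalue $e^p$ has right and left eigenvectors
\[
R(\xi)=e^{-p\xi},\qquad L(0)=u_\infty,\qquad L(\xi)=u_\infty ze^{-p(k-\xi)}\quad(\xi\ge1),
\]
with $\sum LR=1$ and $\sum L=u_\infty e^{p(k-1)}$.
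The \textbf{stationary gas} is the process whose law on $n$ consecutive centers is $e^{-pn}L(\xi)z^{|\sigma|}R(\xi')$, where $\xi,\xi'$ are the initial and final states.
In it, $n\ge1$ consecutive sites are uncovered with probability $u_\infty e^{-pn}$.

\begin{lemma}\label{lem:1d}
Consider the gas on an interval of $n$ permitted centers.
Let it start either with $L$ or in the state $0$, and end either with $R$ or with a free sum over states.
\begin{enumerate}[label=(\roman*)]
\item Its partition function is at most $\exp(pn+C(zk)^2N)$, where $N$ is the number of ends that carry no eigenvector.
\item $T^r(\xi,\xi')=e^{pr}R(\xi)L(\xi')\,(1+O(e^{-2k}))$.
\item Take $\ell$ consecutive permitted centers, at distance more than $2k$ from any end carrying an eigenvector. Given the rods centered farther than $2k$ from them, one of them is occupied with probability at least $z\ell/2$.
\item In the stationary gas, a set $S$ contains no center with probability at most $\exp(-z(1-2zk)|S|)$.
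\end{enumerate}
\end{lemma}

\begin{proof}
The four partition functions in (i) are $e^{pn}$ times $1$, $1$, $u_\infty e^{p(k-1)}$ and $u_{n+k-1}e^{p(k-1)}$.
For (ii), note that $T^r(\xi,0)=e^{p(r-\xi)}u_{r-\xi}$ and $T^r(\xi,\xi')=zT^{r-k+\xi'}(\xi,0)$ for $\xi'\geq 1$.
Both claims now follow from~\eqref{eq:un}.

Whichever other centers are forbidden or fixed, a given center is occupied with probability at most $z$.
So, with probability at least $1-3zk$, no rod is centered within distance $k$ of the interval in (iii).
Inserting a rod proves (iii).
For (iv), reveal $S$ one site at a time.
By the same argument, if no center has been found yet, the next site is a center with probability at least $z(1-2zk)$.
\end{proof}

\section{Layered structure on the scale of the rods}\label{sec:layered}

\subsection{Frames and patterns}

An \textbf{$ij$-square} is the intersection of a block with a plane parallel to $e_i$ and $e_j$.
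A \textbf{frame} labels each $ij$-square with $i$ or $j$, or leaves it \textbf{blank}, subject to the following \emph{exclusion rule}: coplanar squares in two blocks with a common face never carry different labels.

Two perpendicular rods intersect if they lie in the same plane and are centered in the same square or in neighboring squares.
Hence a configuration defines a frame, in which an $ij$-square is labelled $i$ if it contains the center of an $i$-rod.
A layered territory also defines a frame, in which an $ij$-square is labelled $i$ if it contains a conforming $i$-line.

Fix a small $\delta\le1/4$.
For a block $b$, let $n_{ij}=n_{ij}(b)$ be the fraction of its $ij$-squares that are labelled $i$.
The block has \textbf{type $j$} if $n_{ji},n_{jl}\ge1-\delta$, and it is \textbf{mixed} if it has no type.
In a block of type $j$, we forget the labels of the $il$-squares and call these squares \textbf{unrecorded}.
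The types and the recorded labels form the \textbf{pattern} of the frame.
We attach the following notions to a pattern, writing $b\pm e_i$ for the neighbors of $b$ in direction $i$.
\begin{enumerate}
\item A block $b$ of type $j$ is \textbf{$i$-capped} if one of $b\pm e_i$ has type $l$.
\item An $i$-line of $b$ is \textbf{open} if each of the two squares containing it is labelled $i$ or unrecorded. If $b$ is $i$-capped, we also require that the $il$-plane of the line is not labelled $l$ in a neighbor $b\pm e_i$ of type $l$.
\item The \textbf{flaws} of a block of type $j$ are its blank recorded squares and, for each $i$ such that it is $i$-capped, its $ij$-squares labelled $i$.
\item The flaws of a mixed block are its blank $ij$-squares, its $il$-squares not labelled $i$, and its $jl$-squares not labelled $j$. Here the \textbf{axis} $l$ is chosen to minimize their number.
\item A block of type $j$ is \textbf{crossed} if $n_{ij},n_{lj}>0$ and it is not capped.
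\end{enumerate}
Let $f(b)$ be the number of flaws of $b$.
The \textbf{energy} of a pattern $P$ is
\[
\cE(P):=\sum_bf(b)+\frac1k\,\#\{\text{crossed blocks}\}.
\]

The following facts are immediate from the definitions.
If every label of the frame of $\sigma$ is also present in a frame with pattern $P$, then every rod of $\sigma$ is centered on an open line of $P$.
In a flawless block that is not crossed, every site lies on exactly one open line.
The frame of a layered territory has energy zero, and its open lines are the conforming ones.

\begin{lemma}\label{lem:volume}
Let $t(b)\ell^2$ be the number of open lines of $b$.
Then $t(b)\le1-cf(b)/\ell$, except that for a crossed block of type $j$ the term $n_{ij}n_{lj}$ must be added on the right.
\end{lemma}

\begin{proof}
Let $b$ have type $j$.
Put $\alpha=n_{ij}$ and $\beta=n_{lj}$, and let $\epsilon,\epsilon'$ be the fractions of blank $ij$- and $lj$-squares.
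Without capping,
\[
t=(1-\alpha-\epsilon)(1-\beta-\epsilon')+\alpha+\beta\le1+\alpha\beta-(1-\delta)(\epsilon+\epsilon').
\]
If $b$ is $i$-capped, then $t$ drops by at least $(1-\delta)\alpha$, which absorbs $\alpha\beta\le\delta\alpha$.
The same holds for $l$.

For a mixed block, $t=n_{12}n_{13}+n_{21}n_{23}+n_{31}n_{32}$, where $n_{ij}+n_{ji}\le1$.
If these three constraints are equalities, then $1-t=n_{12}n_{23}n_{31}+n_{21}n_{32}n_{13}$.
It follows that $t\le1$ always, with equality only if, for some $(i,j,l)$,
\[
n_{ji}=n_{jl}=1\qquad\text{or}\qquad n_{il}=n_{jl}=n_{ij}+n_{ji}=1.
\]
On the closure of the mixed range only the second case occurs, with $n_{ij},n_{ji}\ge\delta$.
Near such a point, put $\beta=1-n_{il}$ and $\beta'=1-n_{jl}$.
Then
\[
1-t\ge(1-n_{ij}-n_{ji})+n_{ij}\beta+n_{ji}\beta'-\beta\beta'\ge\tfrac\delta4\,f/\ell .
\]
Away from these points, $1-t\ge c$ by compactness, while $f\le3\ell$.
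\end{proof}

\begin{lemma}\label{lem:ends}
Let $b'=b\pm e_i$ and $n=f(b)+f(b')$.
The $i$-lines that are open in exactly one of $b,b'$ are contained in at most $Cn$ planes.
\end{lemma}

\begin{proof}
We may assume that $n<\ell/2$.
Every blank recorded square is a flaw.
So, by the exclusion rule, if both blocks record their $ij$-squares, these labels agree outside $n$ planes.
This proves the lemma when each block has type $i$ or is mixed.

By symmetry, it remains to treat $b$ of type $j$.
If $b'$ has type $l$, then both blocks are $i$-capped and all their open $i$-lines lie in flaws.
Otherwise $b'$ records its $ij$-squares, and by the exclusion rule it has type $j$ or is mixed with axis $i$ or $l$.
Suppose that one of the blocks is $i$-capped, or that $b'$ has axis $i$.
Then the $ij$-squares labelled $i$ are flaws in that block, so the open $i$-lines of both blocks lie in at most $2n$ planes.
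In the remaining cases, all but at most $n$ of the $il$-squares of $b'$ are unrecorded or labelled $i$.
Outside these planes, in both blocks, an $i$-line is open exactly when its $ij$-square is labelled $i$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Given the pattern on $b-e_1,b-e_2,b-e_3$ and the number $n=f(b)+\sum_if(b-e_i)$, there are at most $k^{Cn}$ possibilities for the pattern on $b$.
\end{lemma}

\begin{proof}
If $n=0$, Lemma~\ref{lem:ends} determines the open lines of $b$.
The pattern of a flawless block determines its open lines and is determined by them, so there is at most one possibility.

Let $n\ge1$, and choose the type or axis of $b$.
Suppose that $b$ records its $ij$-squares.
If $b-e_i$ or $b-e_j$ records them too, their labels are known outside $n$ planes.
Otherwise both of these blocks have type $l$, so $n_{il}(b),n_{jl}(b)\le\delta$ and $b$ is mixed.
If its axis is $l$, then $n\ge\ell$ and the bound is trivial.
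If not, its $ij$-squares have a known constant label outside $n$ planes.
\end{proof}

\subsection{Summation over patterns}

Let $V$ be a finite union of cells.
Its \textbf{boundary cells} are those adjacent to the complement.
Suppose that a territory is prescribed on them, and that it is layered around each of them.
For a configuration $\sigma$ of rods centered in $V$ that conforms in the boundary cells, define
\begin{equation}\label{eq:W}
W_V(\sigma):=e^{-p\,\vol(V)}\,z^{|\sigma|}\prod L(\xi)\prod R(\xi').
\end{equation}
The products run over the places where a conforming line enters and leaves $V$, respectively.
The entering states $\xi$ are regarded as part of $\sigma$.
For a pattern $P$, let $W_V(P)$ be the total weight of the configurations whose rods are all centered on open lines.

\begin{proposition}\label{prop:patterns}
There is an absolute constant $c_1>0$ with the following property.
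Let $U$ be a set of $N$ blocks of $V$.
Then
\[
\sum_Pe^{c_1A\cE(P)}\,W_V(P)\le\exp(k^{-10}N),
\]
where $P$ ranges over the patterns on $V$ that agree with the prescribed territory on the boundary cells and have no flaws outside $U$.
\end{proposition}

\begin{proof}
Fix $P$.
Drop the exclusion between different maximal open stretches of the same line.
Let $\mathbb Q$ be the product of the normalized gases on these stretches.
By Lemma~\ref{lem:ends}, the stretches have at most $C\ell\sum f(b)$ ends inside $V$.
By Lemma~\ref{lem:1d}(i), each such end costs at most $e^{C(zk)^2}$, and $(zk)^2\ell\le zkA$.
Since $p\ell^2\ge cA$, Lemma~\ref{lem:volume} gives
\[
W_V(P)\le\exp\Big(-cA\sum_bf(b)+\ell a\sum_{b\text{ crossed}}\alpha_b\beta_b\Big)\,\mathbb Q(\text{no two perpendicular rods meet}).
\]
Here $a:=z\ell^2$, and $\alpha_b=n_{ij}$, $\beta_b=n_{lj}$ for a crossed block of type $j$.
Both numbers lie in $[1/\ell,\delta]$.

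Each $il$-square of such a block contains $\alpha_b\ell$ open $i$-lines and $\beta_b\ell$ open $l$-lines.
Condition on the rods centered farther than $2k$ from the block.
By Lemma~\ref{lem:1d}(iii), the probability that the square does not contain centers of both an $i$-rod and an $l$-rod is at most
\[
1-(1-e^{-\alpha_ba/2})(1-e^{-\beta_ba/2})\le e^{-c\lambda_b},\qquad\lambda_b:=\min\{\alpha_ba,\ \beta_ba,\ \alpha_b\beta_ba^2\}.
\]
Different $il$-squares are conditionally independent, and so are blocks at mutual distance at least $6k$.
Split the blocks into boundedly many classes with this spacing, and keep the class with the largest sum of $\lambda_b$.
This bounds the $\mathbb Q$-probability by $\exp(-c_0\ell\sum\lambda_b)$, where $c_0$ does not depend on $\delta$.
Now $\lambda_b\ge\alpha_b\beta_ba/\delta$ and $\lambda_b\ge a^2/\ell^2$.
Fixing $\delta\le c_0/2$, we obtain $W_V(P)\le e^{-2c_1A\cE(P)}$.

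Reveal the blocks in lexicographic order.
By Lemma~\ref{lem:entropy}, at most $k^{C\sum f(b)}$ patterns have given flaw numbers $(f(b))_{b\in U}$.
The sum is therefore at most $\big(\sum_{f\ge0}k^{Cf}e^{-c_1Af}\big)^N$.
\end{proof}

\subsection{Good cells}

We now define a notion of local order that does not refer to any partition of $\Z^3$.
Let $Q(v)$ be the cube of radius $3r$ around $v$.
A set of rods is \textbf{$n$-coverable} if there are $n$ plane squares of side $k$, in arbitrary positions, such that each rod is centered in one of them and lies in its plane.
Let $C_0$ be the constant, depending on $K$, that is supplied by Proposition~\ref{prop:structure} below.
A site $v$ is \textbf{good with territory $s$} if $s$ is layered on $Q(v)$ and
\begin{enumerate}[label=(G\arabic*)]
\item the nonconforming rods centered in $Q(v)$ are $C_0$-coverable;
\item every plane square of side $r$ in $Q(v)$ that is parallel to some $e_i$, and on which $s\equiv i$, contains the centers of at least $k^3$ conforming rods.
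\end{enumerate}
A cell is \textbf{good} if all its sites are good, and \textbf{bad} otherwise.

Condition (G1) allows fewer than $k^3$ nonconforming rods.
Lemma~\ref{lem:layered}(ii) therefore gives the following.

\begin{lemma}\label{lem:unique}
Let $s,s'$ be layered on a cube of side $r$.
If $s$ satisfies (G1) and $s'$ satisfies (G2) on this cube, then $s=s'$.
In particular, the territory $s_v$ of a good site is unique, and $s_v(w)=s_w(w)$ for every good $w\in Q(v)$.
\end{lemma}

\begin{proposition}\label{prop:structure}
For every $K\ge1$, one can choose $C_0$ so that the following holds.
Let $x$ be a cell, and let $\Delta$ be the cube of cells within distance $3$ of $x$.
Consider the pattern of the frame of $\sigma$.
If the blocks of $\Delta$ contribute at most $K$ to its energy, then $x$ is good.
If they contribute less than $1$, then in addition every rod centered in $x$ conforms.
\end{proposition}

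\begin{proof}
Call a block \emph{exceptional} if it is flawed or crossed.
There are at most $2Kk$ such blocks in $\Delta$, which has $7k^2$ blocks per side.
Call a line across $\Delta$ \emph{clear} if it meets no exceptional block.
In every plane, most lines of each direction are clear, where ``most'' means all but a fraction $O(K/k)$.
By Lemma~\ref{lem:ends}, a clear line is open in all of its blocks or in none; call it \emph{live} in the first case.
Live lines do not meet.
If all three lines through a site are clear, exactly one of them is live.

We claim that live lines do not occur in all three directions.
Suppose that they do.
In some direction, say $1$, at least a quarter of the lines are live.
So at least a quarter of the planes $\{v_2=y\}$ contain no live $3$-line.
Let $H=\{v_3=y'\}$ contain a live $2$-line, and hence no live $1$-line.
Choose one of the above planes that meets $H$ in a clear line.
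Most sites of this line lie on three clear lines, and therefore on a live $2$-line.
Thus $H$ contains live $2$-lines for most values of $v_1$.
In the same way, some plane $\{v_2=y''\}$ contains live $3$-lines for most values of $v_1$.
Two of these lines meet, which proves the claim.

Say that there are no live $3$-lines.
Every horizontal plane then contains live lines of exactly one direction, and this defines a layered territory $s$ on $\Delta$.
A clear line passes through a site on three clear lines, so it is live if and only if it conforms.

A \emph{row} is a straight line of blocks across $\Delta$.
Every row in direction $i$ meets a perpendicular slab of blocks that contains no exceptional block.
In the block where they meet, the open $j$- and $l$-lines are the conforming ones.
Since the open lines partition this block, the same holds for the $i$-lines.
Now apply Lemma~\ref{lem:ends} along the row.
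In every block, the open $i$-lines differ from the conforming ones in at most $CK$ planes, and they do not differ at all if the row has no flaws.

Suppose that at most one of the three rows through $b$ has a flaw, so that $b$ is flawless.
It is not crossed.
Indeed, in a crossed block of type $j$, the open $j$-lines do not form a union of planes, and open $i$-lines meet open $l$-lines; so at least two directions differ from $s$.
Hence the open lines partition $b$, and they are exactly the conforming lines.
At most $3K^2$ blocks lie on two rows with flaws.
The nonconforming rods are therefore $CK^3$-coverable, and there are none if there are no flaws.

Finally, let $b$ be a block as in the previous paragraph, and let $s\equiv i$ on one of its $ij$-squares.
This square is recorded, since otherwise open $l$-lines would cross it.
So it is labelled $i$ and contains the center of an $i$-rod.
A square as in (G2) thus contains at least $(k^2-1)^2-3K^2$ conforming centers.
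\end{proof}

\section{Alignment of the layers}\label{sec:align}

In this section, $s$ is a fixed territory and $\eta$ is a nonempty finite configuration of nonconforming rods.
We assume that $s$ is layered on $Q(v)$ for every center $v$ of $\eta$.
Let $\cN(\eta)$ be the set of conforming rods that meet a rod of $\eta$.
Let $\phi_s(\eta)$ be the probability that none of them is present when the conforming lines carry independent stationary gases.
By Lemma~\ref{lem:1d}(iv),
\[
\phi_s(\eta)\le\bar\phi_s(\eta):=\exp\big(-z(1-2zk)|\cN(\eta)|\big).
\]
A nonconforming rod crosses $k$ conforming lines, so it alone contributes $k^2$ rods to $\cN(\eta)$.

Call $\eta$ \textbf{flat} if its rods are parallel, lie in one plane, and have centers within distance $k/2$ of each other.

\subsection{Only flat sets matter}

\begin{lemma}\label{lem:flat}
Fix a constant $C_1$ and a cube of side $k^4$.
The sum of $z^{|\eta|}\bar\phi_s(\eta)$ over all $C_1$-coverable $\eta$ centered in the cube is at most $e^{-0.9A}$.
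The sets that are not flat contribute at most $e^{-1.3A}$.
\end{lemma}

\begin{proof}
Fix a small $\vartheta>0$, and tile every plane by \emph{fine squares} of side $\lceil\vartheta k\rceil$.
Use a covering of $\eta$ to assign each rod to a pair $(S,j)$, where $j$ is its direction and $S$ is a fine square that contains its center and whose plane contains the rod.
At most $CC_1\vartheta^{-2}$ pairs are used, and their total area is at most $18C_1k^2$.
Call a pair \emph{popular} if it receives more than $(18C_1+2)\vartheta^{-3}$ rods.
Let $Y$ be the disjoint union of the squares of the popular pairs.
There are at most $k^C$ choices for the popular pairs and for the remaining rods.
Given these, the sum of $z^{|\eta|}$ is at most $e^{z|Y|}$.
Since $z|Y|\le CA$, it suffices to prove that
\begin{equation}\label{eq:excess}
|\cN(\eta)|-|Y|\ge0.95k^2,\qquad\text{and}\qquad|\cN(\eta)|-|Y|\ge1.4k^2\ \text{ if $\eta$ is not flat}.
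\end{equation}

In an $ij$-plane, the $i$-rods that meet the $j$-rod centered at $v$ are those centered in $v+J$, for a fixed square $J$ of side $k$.
Let $J'$ be the concentric square of side $k'=k-2\lceil\vartheta k\rceil$.
Then $S+J'\subset v+J$ for every fine square $S\ni v$.
For every nonempty finite set $B$ in the plane,
\begin{equation}\label{eq:iso}
|B+J'|\ge|B|+(k'-1)\big(k'+\min\{k',\diam B\}\big).
\end{equation}
To see this, first add the side of $J'$ along which the diameter is attained.
The result meets at least $k'+\min\{k',\diam B\}$ lines of the other direction, and adding the second side gains $k'-1$ sites on each.

Let $(S,j)$ be popular, with $S$ in the $ij$-plane $H$.
Every $i$-line that meets $S+J'$ crosses all rods assigned to this pair, at distinct sites.
If the line does not conform near $S$, each of these sites lies on a conforming $l$-line.
If more than $\vartheta^3k$ of the $i$-lines do not conform, we thus get $|\cN(\eta)|\ge(18C_1+2)k^2$, and~\eqref{eq:excess} holds.
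We may therefore assume that this happens for no popular pair.

Group the popular pairs into \emph{classes} with the same $H$ and $j$, and let $Y_{H,j}$ be the union of the squares of a class.
All but $CC_1\vartheta k^2$ of the $i$-rods centered in $Y_{H,j}+J'$ belong to $\cN(\eta)$.
By~\eqref{eq:iso}, for small $\vartheta$, this gives at least $|Y_{H,j}|+0.98k^2$ rods.
The rods found for two different classes overlap in at most $Ck$ elements, all on one line.
We distinguish four cases.
\begin{enumerate}
\item There are at least two classes. Then $|\cN(\eta)|-|Y|\ge1.9k^2$.
\item There is one class $(H,j)$, and some $\rho\in\eta$ is not a $j$-rod in $H$. At most $k$ elements of $\cN(\{\rho\})$ are $i$-rods in $H$, so the same bound holds.
\item There is no class, and the rods of $\eta$ are not all parallel and coplanar. Then some two of them are not parallel and coplanar. At most one line crosses both, so $|\cN(\eta)|\ge2k^2-k$.
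\item All rods of $\eta$ are $j$-rods in one $ij$-plane $H$, which also contains $Y$. Let $B$ be the set of their centers. A site of $\eta$ with $s=l$ accounts for $k$ rods of $\cN(\eta)$ by itself, which is at least as many as it would add if its $i$-line conformed. Hence $|\cN(\eta)|\ge|B+J|\ge|(B\cup Y)+J'|$, and~\eqref{eq:iso} gives~\eqref{eq:excess}.\qedhere
\end{enumerate}
\end{proof}

\subsection{The cost of an interface}

The \textbf{anchor} of a flat set is the coordinatewise minimum of its centers.
Define
\[
G(v,s):=\sum_{\eta\text{ flat with anchor }v}z^{|\eta|}\phi_s(\eta).
\]
For constant $s$, this is a number $G_0$ that depends neither on $v$ nor on the value of $s$.
Call $v$ a \textbf{fault} if $s(v)\ne s(v+e_l)$ for some $l$.

\begin{lemma}\label{lem:fault}
If $s$ is layered on $Q(v)$, then $G(v,s)\le G_0+e^{-1.9A}$.
If moreover $v$ is a fault, then $G(v,s)\le G_0-e^{-1.05A}$.
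\end{lemma}

\begin{proof}
Say that the layers are horizontal, and compare $s$ with the constant territory $1$.
Flat sets in the horizontal plane of $v$ give the same total in both cases, by the symmetry that exchanges the first two coordinates.
A single vertical rod also has the same weight in both.
Any other flat set of $n\ge2$ horizontal rods has its rods in distinct layers, so $|\cN(\eta)|=nk^2$.
These sets contribute at most $e^{-1.9A}$.

There remain the sets of at least two vertical rods.
Pair such a set $\eta$, lying in the plane through $v$ parallel to $e_1$, with its image $\eta'$ under the exchange of the first two coordinates about $v$.
At height $y$, let $\eta$ cover $n_y$ sites.
Let $\alpha_y$ and $\beta_y$ be the probabilities that these sites are uncovered when the layer has direction $1$ and $2$, respectively.
For $\eta'$, the two values are exchanged.
If $n_y\le1$, then $\alpha_y=\beta_y$.
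If $n_y\ge2$, the sites lie within $k/2+1$ consecutive sites of one $1$-line, so
\[
\alpha_y\ge u_\infty e^{-p(k/2+1)},\qquad\beta_y=(u_\infty e^{-p})^{n_y},\qquad\alpha_y/\beta_y\ge e^{0.4zk}.
\]
Let $q_a\le1$ be the product of $\beta_y/\alpha_y$ over the layers of $s$ with direction $a$.
Then $\phi_s(\eta)+\phi_s(\eta')=(q_1+q_2)\prod\alpha_y$.
For the constant territory, the same sum is $(1+q_1q_2)\prod\alpha_y$.
The latter exceeds the former by
\[
(1-q_1)(1-q_2)\prod_y\alpha_y\ge0.
\]
If $v$ is a fault, take the two rods centered at $v$ and $v+e_1$.
They cross layers of both directions, so $q_1,q_2\le e^{-0.4zk}$.
Also $\prod\alpha_y=(u_\infty e^{-2p})^k\ge e^{-A-2zk}$.
This pair alone lowers $G$ by at least $cz^2(zk)^2e^{-A}$.
\end{proof}

\section{Orientational symmetry breaking}\label{sec:contours}

\subsection{Finite-volume measures}

Fix $m\in\{1,2,3\}$ and a box $\Lambda$.
Let $\Lambda'$ be the set of sites within distance $10Dr$ of $\Lambda$.
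Sample the $m$-rods from $\pi_m$, and add a set of $n$ other rods, centered in $\Lambda'$, with weight $z^n$.
Keep only the configurations in which all rods are disjoint and every site of $\Lambda'\setminus\Lambda$ is good with the constant territory $m$.
Let $Z_\Lambda$ be their total weight, and let $\P_\Lambda$ be the resulting probability measure.
This definition does not refer to blocks or cells, so
\begin{equation}\label{eq:cov}
\P_{\Lambda+v}\text{ is the translate of }\P_\Lambda\text{ by $v$},\qquad v\in\Z^3.
\end{equation}
Moreover, $\P_\Lambda$ has the Gibbs property in every set at distance more than $4r$ from $\Lambda^c$.
From now on, the sites outside $\Lambda'$ are declared good with territory $m$.

\subsection{Excitations}

Given a configuration, let $\cB$ be the set of bad cells.
On the other cells, put $s(v):=s_v(v)$.
Let $\cM$ be the set of good cells that contain the center of a nonconforming rod.
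Cells in $\cB\cup\cM$ are \textbf{dirty}, and cells at distance more than $3$ from all dirty cells are \textbf{quiet}.
By Lemma~\ref{lem:unique}, $s$ is layered on $Q(v)$ whenever the cell of $v$ is at distance more than $3$ from $\cB$.
We consider only territories with this property that also respect the boundary condition.

For such data $(\cB,\cM,s)$, Lemma~\ref{lem:unique} shows that the indicator that a configuration has these data is the product of three factors:
\begin{enumerate}[label=(\alph*)]
\item the indicator that all rods centered outside the dirty cells conform to $s$;
\item for each cell that is not quiet, the indicator that it has the prescribed status and, if it is good, the prescribed territory;
\item for each quiet cell $x$, the indicator $\chi_x$ that $x$ is good.
\end{enumerate}
Near $\cB$, the boundary condition is included in (b).

For a quiet cell $x$, define $\theta_x$ by
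\[
1-\theta_x:=\prod\frac{e^{pr}R(\xi)L(\xi')}{T^r(\xi,\xi')}.
\]
The product is over the $r^2$ conforming lines of $x$, and $\xi,\xi'$ are their states on entering and leaving $x$.
By Lemma~\ref{lem:1d}(ii), $|\theta_x|\le e^{-k}$.

Let $V_0$ be the box of cells within distance $3$ of a cell meeting $\Lambda'$.
For quiet cells in $V_0$, write
\[
\chi_x=(1-\theta_x)+(\chi_x-1+\theta_x),
\]
and expand the product.
Let $\cK$ be the set of \textbf{marked} cells, where the second term is chosen.
Surround $V_0$ by a thick shell of cells that each carry the factor $1-\theta_x$, and use the weight~\eqref{eq:W} on the enlarged box.
This does not change $Z_\Lambda$, since summing over the shell restores the vectors $L$ and $R$ on the faces of $V_0$.

An \textbf{excitation} is a connected component $\gamma$ of the set of cells within distance $8$ of $\cB\cup\cM\cup\cK$, together with the parts of these three sets that it contains.
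It is \textbf{heavy} if it contains a bad cell, and \textbf{light} otherwise.
Consider a cell $x$ outside all excitations.
Its rods conform, and they interact with the rest of the system only through the states of its lines.
Summing over them, with the factor $1-\theta_x$, gives $e^{pr^3}\prod R(\xi)L(\xi')$.
Since $\sum LR=1$, the sum over configurations factorizes:
\begin{equation}\label{eq:exc}
Z_\Lambda=\sum_{\cB,\cM,\cK,s}\ \prod_\gamma w(\gamma).
\end{equation}
Here $w(\gamma)$ is the sum over configurations in $\gamma$ of $W_\gamma(\sigma)$ times the factors attached to its cells.
It depends on $s$ only through its restriction to $\gamma$.

\begin{lemma}\label{lem:exc}
Let $c_2:=c_1/7^3$.
Fix $\cB,\cM,\cK$ and a finite union $V$ of cells that contains all their excitations.
Prescribe $s$ on the boundary cells of $V$.
Then
\[
\sum_s\prod_\gamma|w(\gamma)|\le\exp(e^{-k}|V|)\,\big(2e^{-c_2A}\big)^{|\cM|}\big(4e^{-c_2KA}\big)^{|\cB|+|\cK|}.
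\]
\end{lemma}

\begin{proof}
Undo the factorization, so that $\prod w(\gamma)$ is a sum over configurations $\sigma$ in $V$.
For given $\sigma$, at most one $s$ contributes.
Indeed, on good cells that are not quiet, $s$ is determined by $\sigma$.
On a quiet cell it is determined by the preceding cells, because $s(v)=i$ if and only if $s(v-re_i)=i$.

Bound the factor of an unmarked quiet cell by $1+e^{-k}$, and that of a marked cell by $(1-\chi_x)+e^{-k}$.
Expand the latter product, and let $\cK'\subset\cK$ be the cells where $1-\chi_x$ is chosen.

Let $U$ consist of the blocks in cells within distance $4$ of $\cB\cup\cM\cup\cK$.
Use the frame of $\sigma$ on $U$, and the frame of $s$ elsewhere.
Around every block outside $U$, the territory is layered and all rods conform.
So this is a frame, it has no flaws outside $U$, and all rods are centered on open lines.
By Proposition~\ref{prop:structure}, its energy is at least $7^{-3}(|\cM|+K|\cB|+K|\cK'|)$.
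Now apply Proposition~\ref{prop:patterns}, noting that $U$ has at most $9^3k^6|\cB\cup\cM\cup\cK|$ blocks and that $e^{-k}\le e^{-c_2KA}$.
\end{proof}

\subsection{Summing over light excitations}

The \textbf{skeleton} of a term in~\eqref{eq:exc} consists of its heavy excitations and its territory.
Given the skeleton, the light excitations form a polymer gas on the cells that are not adjacent to a heavy excitation.
Fix a large absolute constant $\kappa$, and assume that $c_2K\ge3$.

\begin{lemma}\label{lem:light}
For every skeleton and every cell $x$, the light excitations satisfy
\[
\sum_{\gamma\ni x}|w(\gamma)|\,e^{(\kappa+1)|\gamma|}\le e^{-0.85A}.
\]
The bound improves to $e^{-1.28A}$ if we omit the terms in which $\cK=\emptyset$ and the nonconforming rods form a flat set.
\end{lemma}

\begin{proof}
At most $C^n$ excitations through $x$ have $n$ dirty or marked cells, and each has $|\gamma|\le17^3n$.
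By Lemma~\ref{lem:exc}, those with $\cK\ne\emptyset$ or $|\cM|\ge3/c_2$ contribute at most $e^{-2A}$.
The others have bounded size, and their nonconforming rods form a $(3C_0/c_2)$-coverable set $\eta$.
Under $W_\gamma$, the conforming rods form independent stationary gases.
So the terms with a given $\eta$ contribute at most $2z^{|\eta|}\bar\phi_s(\eta)$, and Lemma~\ref{lem:flat} applies.
\end{proof}

The gas of light excitations therefore has partition function $\exp\sum_X\Phi(X)$.
Apply~\eqref{eq:KP2} to the weights $e^{0.84A}w$.
This gives $|\Phi(X)|\le e^{-0.84A-\kappa|X|}$, and shows that the terms of degree at least two contribute at most $e^{-1.68A-\kappa|X|}$.

Call $X$ \textbf{long} if $|X|>k^2$, and \textbf{short} otherwise.
Assign $X$ to the cell obtained by shifting the coordinatewise minimum of its cells by $(8,8,8)$.
The excitation of a flat set is then assigned to the cell of its anchor.
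Let $h_x$ be the sum of $\Phi(X)$ over the short $X$ assigned to $x$.
Let $\psi_x$ be the value of $h_x$ when $s\equiv m$ and there are no heavy excitations.
Within $5D$ cells of $\Lambda$, the boundary condition does not affect short sets.
There $\psi_x$ is a constant $\psi$, which by symmetry is also the value of $h_x$ for the other two constant territories.
A \textbf{fault cell} is a cell that contains a fault.
Faults, heavy excitations, and sites with $s\neq m$ all require a fault or a bad cell in or next to $\Lambda$.

\begin{lemma}\label{lem:h}
We always have $|h_x-\psi_x|\le e^{-0.8A}$.
Suppose that no heavy excitation comes within distance $2k^2$ of $x$.
Then
\[
h_x-\psi_x\le\begin{cases}-e^{-1.1A}&\text{if $x$ is a fault cell},\\ e^{-1.2A}&\text{in any case},\end{cases}
\]
and $h_x=\psi_x$ if there is no fault cell within distance $2k^2$ of $x$.
\end{lemma}

\begin{proof}
The first and last claims follow from the bound on $\Phi$ and the preceding remarks.
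For the rest, we may assume that $x$ is within distance $2k^2$ of a fault cell.

Consider the terms with $\cK=\emptyset$ and a given flat set $\eta$.
Condition (G1) holds automatically.
Under the stationary gases, a square as in (G2) contains at least $cr^2/k$ well-separated intervals of length $\ell$.
By Lemma~\ref{lem:1d}(iii) and a Chernoff bound, it fails (G2) with probability at most $e^{-k^3}$.
These terms therefore contribute $z^{|\eta|}(\phi_s(\eta)+O(e^{-k}))$.
The sum of $z^{|\eta|}$ over flat sets anchored in $x$ is at most $k^Ce^A$.
Together with Lemma~\ref{lem:light}, this gives
\[
h_x=\sum_{v\in x}G(v,s)+O(e^{-1.25A}),\qquad\psi=r^3G_0+O(e^{-1.25A}).
\]
Now apply Lemma~\ref{lem:fault}.
\end{proof}

\subsection{The Peierls estimate}

Expand $e^{\Phi(X)}=1+(e^{\Phi(X)}-1)$ for every long $X$.
This gives
\begin{equation}\label{eq:skel}
Z_\Lambda=e^{\sum_x\psi_x}\sum_{\text{skeletons},\,\cL}\ \prod_{\gamma\text{ heavy}}w(\gamma)\prod_{X\in\cL}\big(e^{\Phi(X)}-1\big)\prod_xe^{h_x-\psi_x},
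\end{equation}
where $\cL$ ranges over families of long sets.

Call a superblock \textbf{irregular} if it comes within $2k^2$ cells of a heavy excitation, a fault cell, or a member of $\cL$.
On regular superblocks, $s$ is constant and $h_x=\psi_x$.
Adjacent regular superblocks have the same value of $s$.
Let $\Gamma$ be a connected component of the set of superblocks adjacent to an irregular one.
As usual, $s$ is constant along the boundary of each component of the complement of $\Gamma$~\cite[Section~7.2]{FV}.
We call this value the \emph{label} of the component.
The set $\Gamma$ with these labels is a \textbf{contour}, and $\|\Gamma\|$ denotes its number of superblocks.

All factors and constraints in~\eqref{eq:skel} are local to a single contour.
Hence $Z_\Lambda e^{-\sum\psi_x}$ is the sum of $\prod\omega(\Gamma)$ over families of non-adjacent contours with matching labels and outer label $m$.
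Here $\omega(\Gamma)$ is the sum of the factors in $\Gamma$ over all skeletons and long sets that give rise to $\Gamma$.
For contours that stay at least one superblock away from $\Lambda^c$, the weight does not depend on $\Lambda$ or $m$.
These \emph{bulk weights} are invariant under translations by superblocks and under permutations of the axes.

\begin{proposition}\label{prop:peierls}
If $K$ is large enough, then $|\omega(\Gamma)|\le e^{-10A\|\Gamma\|}$ for every contour.
\end{proposition}

\begin{proof}
Let $\cF$ be the set of fault cells in $\Gamma$ at distance more than $2k^2$ from all heavy excitations.
A cell with $h_x\ne\psi_x$ lies within distance $4k^2$ of a heavy excitation or within distance $2k^2$ of $\cF$.
So Lemma~\ref{lem:h} gives
\begin{equation}\label{eq:hsum}
\sum_{x\in\Gamma}(h_x-\psi_x)\le\sum_{\gamma\text{ heavy}}|\gamma|-e^{-1.15A}|\cF|.
\end{equation}

Consider an irregular superblock with no heavy excitation or member of $\cL$ within $D/2$ cells.
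There is a fault cell within distance $2k^2$ of it.
By Lemma~\ref{lem:layered}(i), $s$ is layered on the cube of radius $D/4$ around this cell.
The fault therefore extends across the cube and provides at least $D^2/8$ cells of $\cF$.
A connected set of $n$ cells meets at most $C(1+n/D)$ superblocks.
Hence, with an absolute constant $C$,
\begin{equation}\label{eq:size}
\|\Gamma\|\le C\sum_{\gamma\text{ heavy}}\Big(1+\frac{|\gamma|}D\Big)+C\sum_{X\in\cL}\Big(1+\frac{|X|}D\Big)+C\frac{|\cF|}{D^2}.
\end{equation}

Multiply each term of $\omega(\Gamma)$ by $e^{11A\|\Gamma\|}$, and use~\eqref{eq:hsum} and~\eqref{eq:size}.
Since $D\ge e^A$, the total coefficient of $|\cF|$ is negative, and we drop it.
Each heavy excitation acquires a factor of at most $e^{CA+2|\gamma|}$, and each long set a factor of at most $e^{CA+|X|}$.

Use $|e^{\Phi(X)}-1|\le e^{-\kappa|X|}$, and then sum over $s$ by Lemma~\ref{lem:exc} with $V=\Gamma$.
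Every heavy excitation contains a bad cell.
So the heavy excitations through a given cell now have total weight at most $e^{(C-c_2K)A}$, where $C$ does not depend on $K$.
We fix $K$ so that this is at most $D^{-3}$.
The long sets through a given cell have total weight at most $e^{CA-k^2}\le D^{-3}$.
Finally, $e^{-k}D^3\le1$.
Since $\Gamma$ has $D^3\|\Gamma\|$ cells, we obtain $e^{11A\|\Gamma\|}|\omega(\Gamma)|\le e^{3\|\Gamma\|}$.
\end{proof}

\section{Absence of translational symmetry breaking}\label{sec:final}

\subsection{Local observables}

Let $F_1,F_2$ take values in $[-1,1]$ and depend on the rods centered in boxes of cells $S_1,S_2$, far from $\Lambda^c$.
Let $Z_\Lambda(\zeta)$ be the partition function with the extra factor $(1+\zeta_1F_1)(1+\zeta_2F_2)$.
At $\zeta=0$,
\begin{equation}\label{eq:der}
\partial_{\zeta_1}\log Z_\Lambda=\P_\Lambda(F_1),\qquad\partial_{\zeta_1}\partial_{\zeta_2}\log Z_\Lambda=\Cov_{\P_\Lambda}(F_1,F_2).
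\end{equation}

Expand the extra factor, and repeat Section~\ref{sec:contours}.
When the term $\zeta_aF_a$ is chosen, add the cells within distance $8$ of $S_a$ to the set whose components are the excitations.
We call this term a \emph{source}.
The bounds on the weights acquire the factor $|\zeta_a|$, and the size of an excitation grows by at most $C|S_a|$.
Let $\zeta$ be complex with
\begin{equation}\label{eq:radius}
|\zeta_a|\le e^{-C|S_a|},
\end{equation}
where $C$ is a large absolute constant.
Then~\eqref{eq:KP} still holds for the light excitations, and $|\Phi(X)|\le e^{-\kappa|X|}$.
By~\eqref{eq:KP2}, the terms that contain a source change $\sum_xh_x$ by at most $2$, even when added in absolute value.
The proof of Proposition~\ref{prop:peierls} then gives the same bound, since it has a factor $e^{(A-3)\|\Gamma\|}$ to spare.

There is one new feature.
We keep $\psi_x$ at its value for $\zeta=0$, so a regular region $\Omega$ with territory $m'$ now carries a factor $e^{\Psi_{m'}(\Omega)}$.
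Here $\Psi_{m'}(\Omega)$ is the sum over $x\in\Omega$ of the source terms in $h_x$ for the constant territory $m'$, and $|\Psi_{m'}(\Omega)|\le2$.

Fix a cell $o_a\in S_a$.
A set $X$ or an excitation that involves $\zeta_a$ contains all of $S_a$.
So $\omega(\Gamma)$ and $\Psi_{m'}(\Gamma)$ depend on $\zeta_a$ only if $\Gamma$ comes within one superblock of $o_a$.

\subsection{Convergence of the contour expansion}

For a finite union $\Omega$ of superblocks with connected complement, let $Z_m(\Omega)$ be the partition function of the contour model in $\Omega$ with outer label $m$ and bulk weights.
The standard resummation~\cite[Section~7.3]{FV} gives
\begin{equation}\label{eq:PS}
Z_m(\Omega)=e^{\Psi_m(\Omega)}\sum\prod\widehat\omega_m(\Gamma),\qquad
\widehat\omega_m(\Gamma):=\omega(\Gamma)\,e^{-\Psi_m(\Gamma)}\prod_O\frac{Z_{m(O)}(O)}{Z_m(O)}.
\end{equation}
The sum is over families of non-adjacent contours with outer label $m$, without any matching condition.
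The last product is over the bounded components $O$ of the complement of $\Gamma$ whose label $m(O)$ differs from $m$.

Such components lie well inside $\Lambda$.
So the same representation holds for $Z_\Lambda(\zeta)e^{-\sum\psi_x}$, with only bulk partition functions in the ratios.
The following lemma is the usual induction for phases related by symmetry~\cite{Zah}.

\begin{lemma}\label{lem:stable}
Under~\eqref{eq:radius}, all $Z_m(\Omega)$ are nonzero, and $|\widehat\omega_m(\Gamma)|\le e^{-9A\|\Gamma\|}$.
\end{lemma}

\begin{proof}
Suppose that the bound holds for all contours whose support and bounded complementary components together have at most $n$ superblocks.
Let $\Omega$ have at most $n$ superblocks.
There are at most $C^q$ contours of size $q$ through a given superblock.
So~\eqref{eq:KP} holds for the gas~\eqref{eq:PS}, with $8A$ in place of $\kappa$, and $Z_m(\Omega)\ne0$.

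At $\zeta=0$, translation invariance and~\eqref{eq:KP2} give $\log Z_m(\Omega)=\varphi_n\|\Omega\|+O(\|\partial\Omega\|)$.
Here $\partial\Omega$ is the set of superblocks at the boundary of $\Omega$, and $\varphi_n$ is the free energy per superblock of the contours covered by the hypothesis.
By symmetry, $\varphi_n$ does not depend on $m$.

For $\zeta\ne0$, the only other change besides $\Psi_m$ is in the terms $\Phi(X)$ such that $X$ surrounds $o_1$ or $o_2$, or comes within one superblock of it.
Such a set lies within $C\|X\|$ superblocks of that cell.
By~\eqref{eq:KP2}, for every $q\ge1$,
\begin{equation}\label{eq:tail}
\sum_{\text{such }X,\ \|X\|\ge q}|\Phi(X)|\le e^{-7Aq}.
\end{equation}
Hence $|\log Z_m(\Omega)-\varphi_n\|\Omega\||\le C\|\partial\Omega\|$ for all $m$.
For a contour of total volume at most $n+1$, the product of ratios in~\eqref{eq:PS} is therefore at most $e^{C\|\Gamma\|}$.
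Proposition~\ref{prop:peierls} completes the induction.
The same estimate applies to the contours near $\Lambda^c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:stable},
\begin{equation}\label{eq:logZ}
\log Z_\Lambda(\zeta)=\sum_x\psi_x+\Psi_m+\sum_X\Phi(X),
\end{equation}
where $\Psi_m$ is the total over all cells and the last sum is the cluster expansion of the contour gas.
Every term is analytic in the polydisc~\eqref{eq:radius}, and~\eqref{eq:tail} holds uniformly in $\Lambda$.

A term that depends on both $\zeta_1$ and $\Lambda$ comes from a set $X$ whose size is at least a constant times the number of superblocks between $S_1$ and $\Lambda^c$.
By~\eqref{eq:der}, \eqref{eq:tail} and Cauchy's estimate, $\P_\Lambda(F_1)$ converges along every sequence of boxes that increases to $\Z^3$.
The limit does not depend on the sequence.
It defines a Gibbs measure $\P_m$, which is translation invariant by~\eqref{eq:cov}.
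This proves Item~\ref{it:inv}.
The definition of $\P_\Lambda$ also commutes with permutations of the axes, which proves the last assertion of the theorem.

If $S_1$ and $S_2$ are more than $2k^2$ cells apart, no term of $\Psi_m$ depends on both $\zeta_1$ and $\zeta_2$.
A term $\Phi(X)$ does so only if $\|X\|$ is at least a constant times the number of superblocks between them.
Item~\ref{it:dec} follows from~\eqref{eq:der}, \eqref{eq:tail} and Cauchy's estimate, with $\mu=c/(Dr)$.

For Item~\ref{it:loc}, take $\zeta_2=0$ and let $F_1$ be the indicator of $E$.
By translation invariance, we may assume that $S_1$ is a single cell, so the radius in~\eqref{eq:radius} is an absolute constant.
By~\eqref{eq:tail}, the last sum in~\eqref{eq:logZ} contributes $O(e^{-7A})$ to $\P_m(E)$.
The derivative of $\Psi_m$ is the sum of the terms of the light expansion that are linear in the source.
The excitation that consists of the source alone contributes $\pi_m(E)+O(e^{-k})$.
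Every other term contains a dirty or marked cell.
By the bounds in Lemma~\ref{lem:light} and its proof, these terms contribute $O(e^{-0.8A})$ in total.
Thus $|\P_m(E)-\pi_m(E)|\le e^{-A/2}$.
Finally, under $\pi_m$, a given $m$-rod is present with probability $u_\infty ze^{-pk}=z(1+O(zk))$, and no other rod is ever present.
\qed

\end{document}
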